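\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\gap}{\mathrm{gap}}
\newcommand{\lmin}{\lambda_{\min}}
\newcommand{\lmax}{\lambda_{\max}}

\title{Rapid Mixing up to the Spectral Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

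\begin{document}
\maketitle

\begin{abstract}
Eigenvalue conditions can guarantee rapid mixing for the Ising and hardcore models far beyond the tree-uniqueness threshold. We prove a sharp condition of this kind, and locate the computational phase transition that is governed by the minimum eigenvalue of the underlying graph.

For every Ising model on $n$ spins, with interaction matrix $J$ and arbitrary external fields, we show that the Glauber dynamics has spectral gap at least $(1-\lmax(\tanh J))/n$, where $\tanh$ is applied entrywise. This retains the signs of the interactions and places no restriction on the negative eigenvalues. It contains both the spectral Dobrushin condition and the condition of Eldan, Koehler and Zeitouni, and it asymptotically doubles the known range of rapid mixing for the antiferromagnetic Ising model on random regular graphs. The constant $1$ is optimal, and without $\tanh$ no constant suffices. The result follows from a criterion for arbitrary positive distributions on the hypercube, which plays the role of the Bakry--\'Emery criterion.

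For antiferromagnetic two-spin systems on graphs with minimum eigenvalue at least $-\theta$, we determine the threshold between rapid mixing and NP-hardness, asymptotically as $\theta\to\infty$. For the hardcore model it lies at fugacity $1/\theta$, and not at $e/\theta$ as tree uniqueness would suggest. Thus the bound of Chen, Chen, Chen, Yin and Zhang is asymptotically the best that any efficient algorithm can achieve, unless $\mathsf{NP}=\mathsf{RP}$.
\end{abstract}

\tableofcontents

\section{Introduction}

The Ising model is the basic example of a system of interacting binary variables. It is specified by a symmetric matrix $J\in\R^{n\times n}$ with zero diagonal and a vector $h\in\R^n$ of external fields, and its Gibbs distribution is
\[
\mu(x)\propto\exp\Big(\tfrac12x^\intercal Jx+h^\intercal x\Big),\qquad x\in\{\pm1\}^n .
\]
The antiferromagnetic model on a graph $G$ at inverse temperature $\beta>0$ has $J=-\beta A_G$, where $A_G$ is the adjacency matrix. Its counterpart with hard constraints is the hardcore model, which gives each independent set $S$ of $G$ probability proportional to $\lambda^{|S|}$. The standard sampler for both models is the \emph{Glauber dynamics}, which repeatedly resamples a uniformly random coordinate given the others. We write $\gap(\mu)$ for its spectral gap.

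When only the maximum degree $\Delta$ is known, the complexity of these models is well understood. Approximate counting and sampling are tractable in the tree-uniqueness regime and NP-hard beyond it \cite{Wei06,LLY13,Sly10,SS14}. The thresholds are $\tanh\beta=1/(\Delta-1)$ and $\lambda=\lambda_c(\Delta)\approx e/\Delta$.

The spectrum of the interaction carries more information than the degree, and three conditions exploit it. The spectral Dobrushin condition \cite{Hay06,Wu06} takes absolute values, so it cannot see cancellations. The condition of Bauerschmidt and Bodineau \cite{BB19} and Eldan, Koehler and Zeitouni \cite{EKZ22} is $\lmax(J)-\lmin(J)<1$. It sees cancellations, but it fails when $J$ has a very negative eigenvalue, as antiferromagnets of large degree do. A few such eigenvalues can be handled by additional arguments \cite{KLR22,AKV24,MS25}. Finally, Chen, Chen, Chen, Yin and Zhang \cite{CCCYZ25} gave a condition for antiferromagnetic systems that involves only
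\[
\theta(G):=-\lmin(A_G).
\]
They proved rapid mixing for the hardcore model when $\lambda<1/(\theta(G)-1)$, and for the Ising model when $1-e^{-4\beta}\le1/\theta(G)$. On random regular graphs, where $\theta(G)\approx2\sqrt\Delta$, this reaches far beyond uniqueness.

These results do not locate the phase transition. On graphs with $\theta(G)\le\theta$, the degree-based hardness results apply only when $\beta\gtrsim1/\theta$ and $\lambda\gtrsim e/\theta$. This leaves a factor of $4$ for the Ising model and a factor of $e$ for the hardcore model. We close both gaps, and they close from opposite sides. For the Ising model there is a better mixing condition, which applies to every interaction matrix.

\begin{theorem}\label{thm:ising}
Let $\tanh J$ denote the matrix with entries $\tanh J_{uv}$. For every Ising model on $n$ spins, with arbitrary external fields,
\[
\gap(\mu)\ge\frac{1-\lmax(\tanh J)}{n}.
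\]
\end{theorem}

Equality holds for two spins without fields. The condition $\lmax(\tanh J)<1$ cannot be relaxed to $\lmax(\tanh J)<1+\eps$ for any efficient algorithm, unless $\mathsf{NP}=\mathsf{RP}$. It also cannot be replaced by $\lmax(J)<c$ for any $c>0$. We prove both statements in Section~\ref{sec:optimal}.

\begin{corollary}\label{cor:rrg}
Fix $\Delta\ge3$ and $\delta\in(0,1)$, and let $\tanh\beta\le\frac{1-\delta}{2\sqrt{\Delta-1}}$. With high probability over a random $\Delta$-regular graph on $n$ vertices, the antiferromagnetic Ising model has $\gap(\mu)\ge(\delta-o(1))/n$ for all external fields. If the fields are bounded, the mixing time is $O(n\log n)$.
\end{corollary}

The best earlier range that we know of is $\beta<1/(4\sqrt{\Delta-1})$, due to Anari, Koehler and Vuong \cite{AKV24}; see also the discussion in \cite{BHLLR26}. Corollary~\ref{cor:rrg} goes beyond uniqueness for every $\Delta\ge6$.

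We next consider general antiferromagnetic two-spin systems on a graph $G=(V,E)$. After absorbing degree-dependent factors into the vertex activities, such a system takes the form
\begin{equation}\label{eq:two-spin}
\mu(S)=\frac1{Z}\,b^{e(S)}\prod_{v\in S}\lambda_v,\qquad S\subseteq V,
\end{equation}
where $b\in[0,1)$ and $e(S)$ is the number of edges inside $S$. We call it a \emph{$(b,\lambda)$-system} if $0<\lambda_v\le\lambda$ for all $v$. The hardcore model has $b=0$, and the Ising model has $b=e^{-4\beta}$. Define
\[
q=q(b,\lambda):=(1-b)\frac{\ell}{(1+\ell)^2},\qquad\text{where }\ell:=\min\{\lambda,1\}.
\]
In hardness statements, $b$ and $\lambda$ are fixed rational numbers.

\begin{theorem}[Spectral phase transition]\label{thm:transition}
For every $\eps\in(0,1)$ there is $q_0(\eps)>0$ such that the following holds whenever $q=q(b,\lambda)\le q_0(\eps)$.
\begin{enumerate}
\item Every $(b,\lambda)$-system on an $n$-vertex graph with $\theta(G)\le(1-\eps)/q$ has $\gap(\mu)\ge\eps/(2n)$.
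\item Unless $\mathsf{NP}=\mathsf{RP}$, there is no FPRAS for the partition function $Z$ of $(b,\lambda)$-systems on graphs with $\theta(G)\le(1+\eps)/q$. This holds even if all activities equal $\ell$, the maximum degree is $O_\eps(1/q)$, and the girth exceeds any given constant.
\end{enumerate}
\end{theorem}

The first part has an explicit version for all $b$ and $\lambda$, given in Theorem~\ref{thm:two-spin}. For the hardcore model, the second part shows that the missing factor of $e$ cannot be recovered.

\begin{theorem}\label{thm:hardcore}
For every $\eps\in(0,1)$ there is $\lambda_0>0$ such that, unless $\mathsf{NP}=\mathsf{RP}$, the hardcore partition function at fugacity $\lambda$ has no FPRAS on either of the following classes:
\begin{enumerate}
\item graphs with $\theta(G)\le\theta$, if $\theta$ is sufficiently large and $\lambda\ge(1+\eps)/\theta$;
\item $\Delta$-regular graphs with $\theta(G)\le2\sqrt{\Delta-1}$, if $\Delta$ is a sufficiently large odd number and $\frac{1+\eps}{2\sqrt{\Delta-1}}\le\lambda\le\lambda_0$.
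\end{enumerate}
\end{theorem}

\begin{remark}
We do not settle the conjecture, discussed in \cite{CCCYZ25}, that the Glauber dynamics on random regular graphs mixes rapidly up to the reconstruction threshold. For the Ising model that threshold is $\tanh\beta=1/\sqrt{\Delta-1}$, a factor of $2$ beyond Corollary~\ref{cor:rrg}. For the hardcore model, Theorem~\ref{thm:hardcore} shows that any asymptotic improvement on \cite{CCCYZ25} must use more about the graph than its regularity and minimum eigenvalue.
\end{remark}

\subsection{A sharp criterion for rapid mixing on the hypercube}

In $\R^n$, the Bakry--\'Emery criterion \cite{BE85} derives a spectral gap from a one-sided bound on the Hessian of the log-density. Our criterion has the same form.

Let $\mu$ be a strictly positive distribution on $\{\pm1\}^n$. Given a configuration $x$ and coordinates $u\ne v$, write $\mu_{++},\mu_{+-},\mu_{-+},\mu_{--}$ for the probabilities of the four configurations that agree with $x$ outside $\{u,v\}$.

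\begin{definition}[Colligation matrix]
The \emph{colligation matrix} $T_x\in\R^{n\times n}$ of $\mu$ at $x$ has zero diagonal and entries
\[
T_x(u,v):=\frac{\sqrt{\mu_{++}\mu_{--}}-\sqrt{\mu_{+-}\mu_{-+}}}{\sqrt{\mu_{++}\mu_{--}}+\sqrt{\mu_{+-}\mu_{-+}}},\qquad u\ne v .
\]
\end{definition}

Each entry is Yule's coefficient of colligation \cite{Yul12} of a $2\times2$ table. Equivalently, $T_x=\tanh J_x$, where $J_x(u,v)=\frac14\log\frac{\mu_{++}\mu_{--}}{\mu_{+-}\mu_{-+}}$ is the discrete Hessian of $\log\mu$. The matrix is unchanged by external fields.

\begin{theorem}\label{thm:criterion}
Let $\mu$ be a strictly positive distribution on $\{\pm1\}^n$, and let $\delta\in(0,1]$. If
\begin{equation}\label{eq:criterion}
T_x\preceq(1-\delta)I\qquad\text{for every }x\in\{\pm1\}^n,
\end{equation}
then $\gap(\mu)\ge\delta/n$. In particular, the Glauber dynamics has mixing time $O\big(\frac n\delta\log\frac1{\mu_{\min}}\big)$, where $\mu_{\min}=\min_x\mu(x)$.
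\end{theorem}

An Ising model has $J_x=J$ for all $x$, so Theorem~\ref{thm:ising} is a special case.

\subsection{Examples and applications}

Several spectral gap bounds with different proofs follow from Condition~\eqref{eq:criterion} by a matrix inequality. We write $\tanh z=\sum_kt_kz^k$ for $|z|<\pi/2$, and $J^{\circ k}$ for the $k$-th entrywise power of $J$. Recall that $\sum_k|t_k|z^k=\tan z$.

\begin{example}[Spectral Dobrushin condition]
We always have $\lmax(\tanh J)\le\lmax(\tanh|J|)$. So Theorem~\ref{thm:ising} contains the condition $\lmax(\tanh|J|)<1$ of \cite{Hay06,Wu06}.
\end{example}

\begin{example}[Spectral width]
Suppose $\bar J=J+\diag(a)$ satisfies $0\preceq\bar J\preceq(1-\delta)I$, as in \cite{EKZ22}. By the Schur product theorem,
\[
0\preceq\bar J^{\circ k}\preceq I\circ\bar J^{\circ(k-1)}\preceq\diag(a)\qquad\text{for }k\ge2 .
\]
The positive coefficients $t_k$ with $k\ge2$ sum to $\frac12(\tan1+\tanh1)-1<0.16$, and $\tanh a_v\ge0.76\,a_v$ for $a_v\in[0,1]$. Hence
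\[
\tanh J=\sum_kt_k\bar J^{\circ k}-\diag(\tanh a)\preceq\bar J\preceq(1-\delta)I .
\]
This recovers the Poincar\'e inequality of \cite{EKZ22} with the same constant.
\end{example}

\begin{example}[Smooth Hamiltonians]
Suppose $\|J_x\|_2\le c<\pi/4$ for all $x$. Since $\|J_x^{\circ k}\|_2\le c^k$, we get $\gap(\mu)\ge(1-\tan c)/n$. A gap of order $1/n$ for sufficiently small $c$ was proved in \cite{AJKPV24}, following work on $p$-spin glasses \cite{ABXY24}.
\end{example}

\begin{example}[Sherrington--Kirkpatrick model]
Let the $J_{uv}$ with $u<v$ be independent $N(0,\beta^2/n)$ variables. With high probability $\lmax(J)=2\beta+o(1)$ and $\|\tanh J-J\|_2\le\max_u\sum_v|J_{uv}|^3=o(1)$. Hence $\gap(\mu)\ge(1-2\beta-o(1))/n$ for all external fields. The range $\beta<1/2$ is not new. It was reached by Wang \cite{Wan26} and extended to $1/2+\eps$ in \cite{BLO26}, and a gap for all $\beta<1$ at zero field is announced in \cite{Ope26}.
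\end{example}

\begin{example}[Antiferromagnets]\label{ex:antiferro}
If $J=-\beta A_G$, then $\tanh J=-(\tanh\beta)A_G$. So $\gap(\mu)\ge(1-\theta(G)\tanh\beta)/n$ on every graph, whatever its degrees and however many large positive eigenvalues it has.
\end{example}

\subsection{Proof outline}

\paragraph{Rapid mixing.}
We use the discrete Bochner method of Boudou, Caputo, Dai Pra and Posta \cite{BCDP06}. It expands $\|Lf\|^2$ for a Markov generator $L$ and discards a nonnegative term from each two-dimensional face of the cube. G\"obel, Jenssen, Michelen, Pappik, Perkins and Schiller \cite{GJMPPS26} reproved the hardcore bound of \cite{CCCYZ25} by this method; see also \cite{KKO13,BLO26}.

We apply the method to an auxiliary chain, whose conductance on an edge is the geometric mean of the probabilities of its endpoints. These rates are classical, and have been used under Dobrushin-type assumptions \cite{EHMT17}. The new step is the choice of the discarded term. With a suitable harmonic mean on each face, what remains is \emph{exactly} the quadratic form of $I-T_x$. There is no error term to bound by absolute values, so a one-sided assumption suffices.

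The auxiliary chain may be much faster than the Glauber dynamics. However, the Bochner inequality says more than that this chain has a spectral gap. A duality argument in the style of H\"ormander \cite{Hor65} converts it into a Poincar\'e inequality for the Glauber dynamics with no loss. For two-spin systems we use weighted geometric means, which interpolate between this choice and the one that gives the criterion of \cite{CCCYZ25}.

\paragraph{Hardness.}
The usual gadgets \cite{Sly10,SS14} are random regular bipartite graphs. Their two sides block each other, which lowers the effective fugacity and accounts for the factor $e$. Our gadgets are very unbalanced. One side consists of \emph{light} vertices, which are almost never blocked. The other consists of \emph{heavy} vertices, which are rarely occupied but have many light neighbors. Edges among the heavy vertices keep the minimum eigenvalue under control.

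Summing out the light vertices creates an attraction between heavy ones, as in the depletion effect of Asakura and Oosawa \cite{AO54}. Once $q\theta>1$, this attraction exceeds the repulsion that the eigenvalue constraint requires. The free energy then has a convex direction, and we use it to encode maximum independent set. For Ising models of spectral width above $1$, hardness was studied in \cite{Kun24,GKK24}.

\section{Preliminaries}

\subsection{Glauber dynamics and the Poincar\'e inequality}

We identify $x\in\{\pm1\}^n$ with the set of its positive coordinates. We write $x^v$ for $x$ with coordinate $v$ flipped, and $\nabla_vf(x)=f(x^v)-f(x)$. Let $\mu$ have support $\Omega$. An \emph{edge} of $\Omega$ is a pair $\{x,x^v\}\subseteq\Omega$, and a \emph{square} of $\Omega$ is a set $\{x,x^u,x^v,x^{uv}\}\subseteq\Omega$ with $u\ne v$. For an edge $e=\{x,y\}$, let
\[
c_e:=\frac{\mu(x)\mu(y)}{\mu(x)+\mu(y)} .
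\]
The stationary flow of the Glauber dynamics along $e$ is $c_e/n$. Therefore $\gap(\mu)\ge\delta/n$ is equivalent to
\begin{equation}\label{eq:poincare}
\delta\,\Var_\mu(g)\le\sum_{e=\{x,y\}}c_e\,(g(x)-g(y))^2\qquad\text{for all }g:\Omega\to\R .
\end{equation}
The transition matrix is positive semidefinite, so \eqref{eq:poincare} gives mixing time $O(\frac n\delta\log\frac1{\mu_{\min}})$.

\subsection{Results used from the literature}

The proofs of Theorems~\ref{thm:criterion} and~\ref{thm:two-spin} use none of the following.

\begin{lemma}[\cite{Fri08}]\label{lem:friedman}
For fixed $\Delta\ge3$, a random $\Delta$-regular graph has $\theta(G)\le2\sqrt{\Delta-1}+o(1)$ with high probability.
\end{lemma}

\begin{lemma}[\cite{CLV21}]\label{lem:clv}
Consider an Ising model on a graph of maximum degree $\Delta$. Suppose that under every pinning, each free spin takes each value with probability at least $c>0$, and $\Cov\preceq C\diag(\Var)$. Then the mixing time of the Glauber dynamics is $O_{\Delta,c,C}(n\log n)$.
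\end{lemma}

\begin{lemma}[\cite{SS14}]\label{lem:slysun}
Let $\Delta\ge3$. Unless $\mathsf{NP}=\mathsf{RP}$, there is no FPRAS on $\Delta$-regular graphs for the hardcore model with $\lambda>\lambda_c(\Delta)=(\Delta-1)^{\Delta-1}/(\Delta-2)^\Delta$, or for the zero-field antiferromagnetic Ising model with $\tanh\beta>1/(\Delta-1)$.
\end{lemma}

\begin{lemma}[\cite{AK00}]\label{lem:apx}
There is $\xi\in(0,1)$ such that, for $N$-vertex graphs $H$ of maximum degree $3$, it is NP-hard to estimate the independence number $\alpha(H)$ within additive error $\xi N$.
\end{lemma}

\begin{lemma}[\cite{FO05,CRV15,LLV17}]\label{lem:concentration}
There is a constant $C_0$ such that the following holds for every fixed $D\ge C_0$. Let $A$ be the adjacency matrix of a random graph on $m$ vertices with independent edges, each of probability at most $D/m$. With probability $1-o(1)$ as $m\to\infty$, the principal submatrix of $A-\E A$ on the vertices of degree at most $20D$ has spectral norm at most $C_0\sqrt D$.
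\end{lemma}

\section{Proof of the Criterion}

\subsection{From an auxiliary chain to the Glauber dynamics}

Let $\mu$ have support $\Omega\subseteq\{\pm1\}^n$, connected by its edges. For $x\in\Omega$ let $V_x=\{v:x^v\in\Omega\}$. Choose a positive weight for every edge and a nonnegative weight for every square. We write $Q_v(x)$ for the weight of $\{x,x^v\}$ and $R_{uv}(x)$ for the weight of $\{x,x^u,x^v,x^{uv}\}$, with $R_{uv}(x)=0$ if $x^{uv}\notin\Omega$. Define $\Gamma_x\in\R^{V_x\times V_x}$ to have zero diagonal and entries
\[
\Gamma_x(u,v):=1-\frac{R_{uv}(x)}{W_{uv}(x)},\qquad\text{where }W_{uv}(x):=\frac{Q_u(x)Q_v(x)}{\mu(x)} .
\]

\begin{lemma}\label{lem:bochner}
Let $\delta>0$. Suppose there are vectors $w_x\in\R^{V_x}$, $x\in\Omega$, such that
\begin{enumerate}
\item $\Gamma_x+\diag(w_x)\succeq0$ for every $x\in\Omega$;
\item $\dfrac{\mu(y)\,w_x(v)+\mu(x)\,w_y(v)}{\mu(x)+\mu(y)}\le1-\delta$ for every edge $\{x,y\}$ with $y=x^v$.
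\end{enumerate}
Then $\gap(\mu)\ge\delta/n$.
\end{lemma}

\begin{proof}
For $f:\Omega\to\R$, define
\[
F_x(v):=\frac{Q_v(x)}{\mu(x)}\nabla_vf(x)\qquad\text{and}\qquad Lf(x):=\sum_{v\in V_x}F_x(v).
\]
For distinct $u,v\in V_x$, the definition of $\Gamma_x$ gives
\[
\mu(x)F_x(u)F_x(v)=\mu(x)\Gamma_x(u,v)F_x(u)F_x(v)+R_{uv}(x)\nabla_uf(x)\nabla_vf(x).
\]
Hence
\begin{equation}\label{eq:expand}
\E_\mu[(Lf)^2]=\sum_x\mu(x)\,F_x^\intercal(I+\Gamma_x)F_x+\sum_x\sum_{u\ne v\in V_x}R_{uv}(x)\nabla_uf(x)\nabla_vf(x).
\end{equation}
The sum of $\nabla_uf\,\nabla_vf$ over the four corners of a square equals
\[
\big(f(x)-f(x^u)-f(x^v)+f(x^{uv})\big)^2 .
\]
Since $R$ is constant and nonnegative on each square, the last term of \eqref{eq:expand} is nonnegative.

Orient the edges arbitrarily. For $e=(x,y)$ with $y=x^v$, let $j_e=Q_v(x)(f(y)-f(x))$. The two assumptions, applied in turn, give
\begin{equation}\label{eq:flow}
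\begin{aligned}
\E_\mu[(Lf)^2]&\ge\sum_x\mu(x)\sum_{v\in V_x}(1-w_x(v))F_x(v)^2\\
&=\sum_{e=(x,y)}j_e^2\Big(\frac{1-w_x(v)}{\mu(x)}+\frac{1-w_y(v)}{\mu(y)}\Big)
\ \ge\ \delta\sum_e\frac{j_e^2}{c_e}.
\end{aligned}
\end{equation}

Now let $g$ have mean zero. The operator $L$ is self-adjoint on $L^2(\mu)$, and its kernel consists of the constants because $\Omega$ is connected. So we can choose $f$ with $-Lf=g$. Summation by parts, the Cauchy--Schwarz inequ.\ and \eqref{eq:flow} give
\[
\E_\mu[g^2]=-\E_\mu[g\,Lf]=\sum_{e=(x,y)}j_e\,(g(y)-g(x))
\le\Big(\frac{\E_\mu[g^2]}{\delta}\Big)^{1/2}\Big(\sum_{e=(x,y)}c_e\,(g(y)-g(x))^2\Big)^{1/2}.
\]
This rearranges to \eqref{eq:poincare}.
\end{proof}

The weights $Q$ do not appear in the conclusion, so we may choose them only to simplify $\Gamma_x$.

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Let $Q_v(x)=\sqrt{\mu(x)\mu(x^v)}$. On a square with free coordinates $u,v$, set
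\[
m_+=\sqrt{\mu_{++}\mu_{--}},\qquad m_-=\sqrt{\mu_{+-}\mu_{-+}},\qquad R_{uv}=\frac{2m_+m_-}{m_++m_-}.
\]
Then $W_{uv}(x)=\sqrt{\mu(x^u)\mu(x^v)}$. This equals $m_-$ if $x_u=x_v$, and $m_+$ otherwise. In both cases,
\[
\Gamma_x(u,v)=-x_ux_v\,\frac{m_+-m_-}{m_++m_-}=-x_ux_v\,T_x(u,v).
\]
Thus $\Gamma_x=-\diag(x)\,T_x\diag(x)\succeq-(1-\delta)I$. Apply Lemma~\ref{lem:bochner} with $w_x(v)=1-\delta$ for all $x$ and $v$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rrg}]
The gap follows from Example~\ref{ex:antiferro} and Lemma~\ref{lem:friedman}. Pinning replaces $\tanh J$ by a principal submatrix, so \eqref{eq:poincare} holds with constant $\delta/2$ under every pinning. For $g(x)=\sum_va_vx_v$, the right-hand side of \eqref{eq:poincare} is
\[
\sum_va_v^2\,\E[\Var(x_v\mid x_{-v})]\le\sum_va_v^2\,\Var(x_v).
\]
So $\Cov\preceq(2/\delta)\diag(\Var)$ under every pinning. With bounded fields the marginals are bounded below, and Lemma~\ref{lem:clv} applies.
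\end{proof}

\subsection{Optimality of the criterion}\label{sec:optimal}

The antiferromagnet on a $\Delta$-regular graph with $\tanh\beta=1/(\Delta-2)$ has $\lmax(\tanh J)\le\Delta/(\Delta-2)$. Taking $\Delta$ large in Lemma~\ref{lem:slysun} shows that, for every $\eps>0$, there is no FPRAS under the assumption $\lmax(\tanh J)<1+\eps$ unless $\mathsf{NP}=\mathsf{RP}$. We next show that the hyperbolic tangent is needed.

\begin{proposition}
For every $c>0$ there are zero-field Ising models on $n$ spins, with $n$ arbitrarily large, such that $\lmax(J)\le c$ and $\gap(\mu)\le e^{-\Omega(n)}$.
\end{proposition}

\begin{proof}
Divide $n=km$ spins into $k$ groups of even size $m$. Let $S_i$ be the sum of the spins in group $i$, and let $\bar S$ be the average of the $S_i$. Set
\[
\mu(x)\propto\exp\Big(-\frac c2\sum_i(S_i-\bar S)^2\Big).
\]
The Hessian of the exponent is negative semidefinite, with diagonal entries $-c(1-1/k)$. Removing the diagonal gives $J\preceq cI$.

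Add a real variable $z$, and give $(x,z)$ density proportional to $\exp(-\frac c2\sum_i(S_i-z)^2)$. Then $x\sim\mu$. Given $x$, the variable $z$ is $N(\bar S,1/(ck))$. Given $z$, the $S_i$ are i.i.d. The density of $z$ is proportional to $\vartheta_m(z)^k$, where
\[
\vartheta_m(z)=\sum_{s\in2\mathbb Z}\binom{m}{(m+s)/2}\binom{m}{m/2}^{-1}e^{-c(s-z)^2/2}.
\]
As $m\to\infty$, this tends to $\vartheta(z)=\sum_{s\in2\mathbb Z}e^{-c(s-z)^2/2}$. By Poisson summation, $\vartheta(z)$ is proportional to $\sum_{j\in\mathbb Z}e^{-\pi^2j^2/(2c)}\cos(\pi jz)$, so $\vartheta(0)=\vartheta(2)>\vartheta(1)$. Also $\E[S_i\mid z]\to z$ for $z\in\{0,2\}$.

We may therefore fix $m$ and $\gamma>0$ so that the intervals $I_j=[j-\gamma,j+\gamma]$ satisfy
\[
\min_{I_0\cup I_2}\vartheta_m\ge e^\gamma\max_{I_1}\vartheta_m,\qquad
\E[S_i\mid z]<\tfrac12\ \text{ on }I_0,\qquad
\E[S_i\mid z]>\tfrac32\ \text{ on }I_2 .
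\]
For large $k$, Chebyshev's inequality gives
\[
\mu(\bar S<1)\ge\tfrac12\Pr[z\in I_0],\qquad
\mu(\bar S>1)\ge\tfrac12\Pr[z\in I_2],\qquad
\mu\big(|\bar S-1|\le\tfrac2k\big)\le2\Pr[z\in I_1].
\]
One update changes $\bar S$ by at most $2/k$. Using the indicator of $\{\bar S>1\}$ as a test function, we get $\gap(\mu)\le8e^{-\gamma k}$.
\end{proof}

\section{Rapid Mixing for Antiferromagnetic Two-Spin Systems}

For $b\in[0,1)$ and $\lambda>0$, define
\[
\tau(b,\lambda):=\min\Big\{\frac{\lambda s^2+t^2}{1+\lambda}\ :\ 0\le t\le s\le1,\ \ (1-s^2)(1-t^2)=b(1+st)^2\Big\}.
\]

\begin{theorem}\label{thm:two-spin}
Every $(b,\lambda)$-system on an $n$-vertex graph $G$ satisfies
\[
\gap(\mu)\ge\frac{1-\theta(G)\,\tau(b,\lambda)}{n}.
\]
\end{theorem}

The choice $t=0$ gives $\tau\le(1-b)\lambda/(1+\lambda)$, which is the range obtained in \cite{CCCYZ25}. The choice $s=t$ gives $\tau\le(1-\sqrt b)/(1+\sqrt b)$, which is Example~\ref{ex:antiferro}.

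\begin{proof}
We may assume $\theta(G)\tau(b,\lambda)<1$. Suppose first that $b>0$, and let $(s,t)$ attain the minimum. Then $s<1$, and we can define $a\in\R$ by
\[
b^{-a}=\frac{1+st}{1-s^2}.
\]
For $v\notin S$, give the edge $\{S,S\cup\{v\}\}$ the weight $\mu(S)^{1-a}\mu(S\cup\{v\})^a$.

Consider a square with smallest corner $S$ and free coordinates $u,v$. Let $r_u=\mu(S\cup\{u\})/\mu(S)$, define $r_v$ likewise, and put $W=\mu(S)(r_ur_v)^a$.

If $u$ and $v$ are not adjacent in $G$, then $W_{uv}=W$ at all four corners. We take $R_{uv}=W$, so the corresponding entries of $\Gamma$ vanish.

If they are adjacent, then $\mu(S\cup\{u,v\})=b\,r_ur_v\,\mu(S)$. At the corners containing zero, one and two of $u,v$, the values of $W_{uv}$ are
\[
W,\qquad b^aW,\qquad b^{2a-1}W .
\]
We take $R_{uv}=(1-s^2)W$. The corresponding entries of $\Gamma$ are
\[
s^2,\qquad1-(1-s^2)b^{-a}=-st,\qquad1-\frac{b(1+st)^2}{1-s^2}=t^2 .
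\]

Thus $\Gamma_x=D_xA_GD_x$, where $D_x$ is diagonal, with entry $s$ at unoccupied vertices and $-t$ at occupied ones. The first assumption of Lemma~\ref{lem:bochner} holds with $w_x(v)=\theta(G)D_x(v,v)^2$. For the edge $\{S,S\cup\{v\}\}$, the quantity in the second assumption is
\[
\theta(G)\,\frac{r_vs^2+t^2}{1+r_v}\le\theta(G)\,\tau(b,\lambda),
\]
because $r_v\le\lambda$ and $s\ge t$. This proves the theorem for $b>0$.

Finally, $\tau(b,\lambda)\le\lambda/(1+\lambda)=\tau(0,\lambda)$. So the case $b=0$ follows by letting $b\to0$ in \eqref{eq:poincare}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transition}, part 1]
Let $y\in(0,\ell]$ solve $y/(1+y)^2=q$, and take $s^2=y/\ell$ and $t^2=y\ell$. This pair is feasible, since $st=y$ and
\[
(1-s^2)(1-t^2)=(1+y)^2-y\,\frac{(1+\ell)^2}{\ell}=b(1+y)^2 .
\]
Its objective value is $y$, both when $\lambda\le1$ and when $\lambda>1$. From $y\le1$ we get $y\le4q$, and therefore
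\[
\tau(b,\lambda)\le y=q(1+y)^2\le q(1+4q)^2 .
\]
If $\theta(G)\le(1-\eps)/q$ and $q$ is small enough, then $\theta(G)\tau(b,\lambda)\le1-\eps/2$.
\end{proof}

\section{Hardness beyond the Spectral Threshold}

We now prove the second part of Theorem~\ref{thm:transition}. We may assume that $\eps$ is rational and that $\lambda=\ell\le1$. All activities will equal $\lambda$. Write $\rho=\lambda/(1+\lambda)^2$, so that $q=(1-b)\rho$. With $\xi$ from Lemma~\ref{lem:apx}, set
\[
\kappa=\frac{\eps}{12},\qquad\eta=\frac{\kappa^2}{16},\qquad\gamma=\frac{\xi\eta^3}{100},\qquad B=\Big\lceil\frac4{\gamma^2}\Big\rceil .
\]
These constants depend only on $\eps$. We take $q_0\le\gamma$ sufficiently small in terms of them. Given $b$, $\lambda$ and a girth $g_0$, we then take a sufficiently large integer $M$. In Sections~\ref{sec:graph} and~\ref{sec:trim}, asymptotic notation refers to $M\to\infty$, uniformly in the input graph.

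Throughout, the input $H$ is an $N$-vertex graph of maximum degree $3$.

\subsection{A variational problem}

For $z\ge0$, define
\[
\varphi(z):=\frac1\rho\log\frac{1+\lambda e^{-z}}{1+\lambda}+(1+\lambda)z-\frac{1-\eta}{2}z^2,\qquad\varphi^*:=\sup_{z\ge0}\varphi(z).
\]
For $\mathbf z\in\R_{\ge0}^{V(H)}$, define
\[
\Phi(\mathbf z):=\sum_i\varphi(z_i)-\kappa\sum_{ij\in E(H)}z_iz_j .
\]

\begin{lemma}\label{lem:variational}
The supremum $\varphi^*$ is attained at some $z^*\le\kappa$, and $\varphi^*\ge2\eta^3/3$. Moreover, for every $\mathbf z\ge0$,
\[
\Phi(\mathbf z)+2\sum_i\sqrt{z_i/B}\le\varphi^*\alpha(H)+\gamma N .
\]
\end{lemma}

\begin{proof}
We have $\varphi(0)=\varphi'(0)=0$ and
\[
\varphi''(z)=\frac{e^{-z}(1+\lambda)^2}{(1+\lambda e^{-z})^2}-1+\eta .
\]
The fraction is nondecreasing in $\lambda\in(0,1]$, so it lies between $e^{-z}$ and $\cosh^{-2}(z/2)$.

The lower bound gives $\varphi''(z)\ge\eta-z$, and hence $\varphi(2\eta)\ge2\eta^3/3$.

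The upper bound gives $\varphi'(z)\le2\tanh(z/2)-(1-\eta)z$. The function $2\tanh(z/2)/z$ is strictly decreasing. It is at most $1-\kappa^2/16=1-\eta$ at $z=\kappa$, and less than $0.93$ at $z=1$. Thus $\varphi'<0$ on $(\kappa,\infty)$, and $\varphi'\le-1/20$ on $[1,\infty)$.

It follows that $\varphi$ attains its maximum in $[0,\kappa]$, and that $\Phi$ attains its maximum over the nonnegative orthant at some $\mathbf z\in[0,\kappa]^{V(H)}$. We now argue as Motzkin and Straus do \cite{MS65}. Suppose $z_i,z_j>0$ for an edge $ij$. The second derivative of $\Phi$ in the direction $e_i-e_j$ is
\[
\varphi''(z_i)+\varphi''(z_j)+2\kappa\ge2\eta>0,
\]
which contradicts maximality. So the support of $\mathbf z$ is independent, and $\max\Phi\le\varphi^*\alpha(H)$.

Finally, the derivative of $2\sqrt{z/B}$ is at most $1/\sqrt B\le1/20$ on $[1,\infty)$. So lowering a coordinate $z_i>1$ to $1$ does not decrease the left-hand side of the claimed inequality. When all $z_i\le1$, the added sum is at most $2N/\sqrt B\le\gamma N$.
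\end{proof}

\subsection{The random graph and its partition function}\label{sec:graph}

For each $i\in V(H)$, create a set $U_i$ of $n_0$ light vertices and a set $V_i$ of $n_1$ heavy vertices, where
\[
n_0=\lfloor M/\rho\rfloor,\qquad n_1=\big\lfloor Me^{B(1+\lambda)}/\lambda\big\rfloor .
\]
Both numbers are at most $e^{2B}M/\lambda$. Form a graph $G_0$ by joining each pair $\{u,v\}$ independently with probability
\[
P_{uv}=\frac1{M(1-b)}\times
\begin{cases}
B&\text{if one vertex is in $U_i$ and the other in $V_i$},\\
(1-\eta)B^2&\text{if both are in $V_i$},\\
\kappa B^2&\text{if one is in $V_i$ and the other in $V_j$, with $ij\in E(H)$},\\
0&\text{otherwise}.
\end{cases}
\]
Define
\[
F:=M\Big(N\,\frac{\log(1+\lambda)}{\rho}+\varphi^*\alpha(H)\Big).
\]

\begin{lemma}\label{lem:free-energy}
With probability at least $0.9$, we have $|\log Z(G_0)-F|\le52\gamma MN$.
\end{lemma}

\begin{proof}
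For a vertex set $S$, let $l_i=|S\cap U_i|$, $k_i=|S\cap V_i|$ and $z_i=Bk_i/M$. Put
\[
\mathcal H(l,k):=\sum_il_iz_i+M\Big(\frac{1-\eta}2\sum_iz_i^2+\kappa\sum_{ij\in E(H)}z_iz_j\Big).
\]
Counting pairs gives
\begin{equation}\label{eq:energy}
\mathcal H(l,k)-O(N)\le(1-b)\sum_{\{u,v\}\subseteq S}P_{uv}\le\mathcal H(l,k),
\end{equation}
where the error comes from replacing $\binom{k_i}2$ by $k_i^2/2$.

\medskip\noindent\emph{Upper bound.}
By independence and \eqref{eq:energy}, we have $\E\,b^{e(S)}\le\exp(-\mathcal H(l,k)+O(N))$. Summing over the subsets of $U_i$ produces the factor $(1+\lambda e^{-z_i})^{n_0}$.

For the heavy vertices, use $\binom nk\le(en/k)^k$ and $y(1-\log y)\le2\sqrt y$, with $y=k_i/M=z_i/B$. This gives
\[
\binom{n_1}{k_i}\lambda^{k_i}\le\exp\Big(M\big[(1+\lambda)z_i+2\sqrt{z_i/B}\,\big]\Big).
\]
There are $(n_1+1)^N$ choices of $k$. So Lemma~\ref{lem:variational} gives
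\begin{equation}\label{eq:upper}
\log\E Z(G_0)\le F+\gamma MN+O(N\log M)\le F+2\gamma MN .
\end{equation}

\medskip\noindent\emph{Lower bound.}
Let $k_i=\lfloor Mz^*/B\rfloor$ for $i$ in a maximum independent set of $H$, and $k_i=0$ otherwise. Let $l_i$ maximize $\binom{n_0}{l}(\lambda e^{-z_i})^l$ over $l$. Then
\[
\binom{n_0}{l_i}\lambda^{l_i}e^{-l_iz_i}\ge\frac{(1+\lambda e^{-z_i})^{n_0}}{n_0+1},
\qquad
\binom{n_1}{k_i}\lambda^{k_i}\ge e^{M(1+\lambda)z_i}.
\]
The second bound follows from $\binom nk\ge(n/k)^k$ and $k_i\le M/2$.

Let $\mathcal F$ be the family of sets $S$ with $|S\cap U_i|\le l_i$ and $|S\cap V_i|\le k_i$ for all $i$. Let $Z_{\mathcal F}$ be the partition function restricted to $\mathcal F$. For $t\in[0,1]$, let $G(t)$ be the random graph with edge probabilities $tP_{uv}$, and let $\Lambda(t)=\E\log Z_{\mathcal F}(G(t))$. The two bounds above give
\begin{equation}\label{eq:start}
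\Lambda(0)-\mathcal H(l,k)\ge F-O(N\log M).
\end{equation}

Let $\pi_{uv}(G)$ be the probability that $u,v\in S$ under the Gibbs distribution of $G$ restricted to $\mathcal F$. Adding the edge $uv$ to $G-uv$ multiplies $Z_{\mathcal F}$ by $1-(1-b)\pi_{uv}(G-uv)$. Hence
\[
\Lambda'(t)=\sum_{\{u,v\}}P_{uv}\,\E\log\big(1-(1-b)\pi_{uv}(G(t)-uv)\big).
\]
The family $\mathcal F$ is downward closed and $b<1$. So each vertex is occupied with conditional probability at most $\lambda/(1+\lambda)$, given the other vertices. Therefore $(1-b)\pi_{uv}\le q$.

For $y\in[0,q]$ we have $\log(1-y)\ge-y/(1-q)$. The edge $uv$ is absent with probability at least $1-P_{uv}$, independently of the other edges, so
\[
\E\,\pi_{uv}(G(t))\ge(1-P_{uv})\,\E\,\pi_{uv}(G(t)-uv).
\]
Since $P_{uv}=o(1)$, these facts give
\[
\Lambda'(t)\ge-(1+3q)\,\E\Big[(1-b)\sum_{\{u,v\}}P_{uv}\,\pi_{uv}(G(t))\Big]\ge-(1+3q)\,\mathcal H(l,k).
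\]
The last step uses \eqref{eq:energy} and the monotonicity of $\mathcal H$ in its arguments.

As the mode of a binomial distribution, $l_i$ is at most $(n_0+1)\lambda/(1+\lambda)\le3M$. Also $z_i\le\kappa\le1/12$, and $z_iz_j=0$ on the edges of $H$. So $\mathcal H(l,k)\le MN/3$. Integrating over $t$ and using \eqref{eq:start} and $q\le\gamma$, we obtain
\begin{equation}\label{eq:lower}
\E\log Z(G_0)\ge\Lambda(1)\ge F-qMN-O(N\log M)\ge F-2\gamma MN .
\end{equation}

\medskip\noindent\emph{Concentration.}
Let $Y=\log\E Z(G_0)-\log Z(G_0)$. By \eqref{eq:upper} and \eqref{eq:lower}, we have $\E Y\le4\gamma MN$. Markov's inequality gives $\Pr[Y\le-y]\le e^{-y}$, so
\[
\E|Y|\le4\gamma MN+2\le5\gamma MN .
\]
Thus $|Y|\le50\gamma MN$ with probability at least $0.9$. By \eqref{eq:upper}, \eqref{eq:lower} and Jensen's inequality, $\log\E Z(G_0)$ is within $2\gamma MN$ of $F$.
\end{proof}

\subsection{The minimum eigenvalue}\label{sec:trim}

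We partition the potential edges of $G_0$ into \emph{blocks}. For each $i$, one block consists of the edges inside $U_i\cup V_i$. For each $ij\in E(H)$, one block consists of the edges between $V_i$ and $V_j$. Each vertex belongs to at most four blocks. Since $q\le\lambda(1-b)$, each block satisfies the hypothesis of Lemma~\ref{lem:concentration} with
\[
D:=2B^2e^{2B}/q .
\]
Obtain $G$ from $G_0$ by deleting
\begin{itemize}
\item every vertex of degree more than $20D$ in some block;
\item every vertex of a block for which the conclusion of Lemma~\ref{lem:concentration} fails;
\item every vertex on a cycle of length at most $g_0$.
\end{itemize}
Then $G$ has maximum degree at most $80D=O_\eps(1/q)$ and girth more than $g_0$.

\begin{lemma}\label{lem:trim}
We always have $\theta(G)\le(1+\eps)/q$. With probability at least $0.8$, we also have $|\log Z(G)-F|\le53\gamma MN$.
\end{lemma}

\begin{proof}
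Let $x$ be a unit vector supported on $V(G)$. Put $X_i=\sum_{v\in U_i}x_v$ and $Y_i=B\sum_{v\in V_i}x_v$. Let $c=1/(1-\eta-3\kappa)$, so that $c\le1+\eps/2$.

The matrix $\E A_{G_0}$ differs from a matrix that is constant on each pair of parts by a diagonal matrix with entries in $[0,1]$. Hence
\begin{align*}
x^\intercal(\E A_{G_0})x+1
&\ge\frac1{M(1-b)}\Big(2\sum_iX_iY_i+(1-\eta)\sum_iY_i^2+2\kappa\sum_{ij\in E(H)}Y_iY_j\Big)\\
&\ge\frac1{M(1-b)}\sum_i\Big(2X_iY_i+\frac{Y_i^2}{c}\Big)\\
&\ge-\frac{c}{M(1-b)}\sum_iX_i^2\ \ge\ -\frac{c\,n_0}{M(1-b)}\ \ge\ -\frac cq .
\end{align*}
The second line uses that $H$ has maximum degree $3$.

Summing the bound of Lemma~\ref{lem:concentration} over the blocks gives $|x^\intercal(A_{G_0}-\E A_{G_0})x|\le4C_0\sqrt D$. Since $\sqrt D=O_\eps(q^{-1/2})$, a sufficiently small $q_0$ ensures
\[
\theta(G)\le c/q+1+4C_0\sqrt D\le(1+\eps)/q .
\]

Deleting a vertex changes $\log Z$ by at most $\log(1+\lambda)\le\lambda$. By the Chernoff bound, a given vertex is deleted for the first reason with probability at most $4e^{-D}$. The second reason has probability $o(1)$. The third has probability at most $\sum_{k\le g_0}(4D)^{k-1}\max_{u,v}P_{uv}=o(1)$. Moreover,
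\begin{equation}\label{eq:size}
\lambda\,|V(G_0)|\le2e^{2B}MN .
\end{equation}
So for $q_0$ small and $M$ large, the expected change in $\log Z$ is at most $\gamma MN/10$. Markov's inequality and Lemma~\ref{lem:free-energy} complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transition}, part 2]
The graph $G$ is constructed from $H$ in randomized polynomial time and belongs to the required class. Suppose we can estimate $\log Z(G)$ within $2\gamma MN$ with probability $0.9$; an FPRAS does this. By Lemma~\ref{lem:trim}, with probability at least $0.7$ we then know $F$ within $55\gamma MN$. This determines $\alpha(H)$ within
\[
\frac{55\gamma N}{\varphi^*}\le\frac{165\gamma N}{2\eta^3}<\xi N .
\]
By Lemma~\ref{lem:apx}, this implies $\mathsf{NP}\subseteq\mathsf{BPP}$, and hence $\mathsf{NP}=\mathsf{RP}$.
\end{proof}

By \eqref{eq:size}, the same proof rules out approximating $Z(G)$ within a factor $e^{\zeta|V(G)|}$, for a constant $\zeta=\zeta(\eps,\lambda)>0$.

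\subsection{The hardcore model and regular graphs}

\begin{proof}[Proof of Theorem~\ref{thm:hardcore}]
Choose $\lambda_0\le q_0(\eps/2)$ with $(1+\eps/2)(1+\lambda_0)^2\le1+3\eps/4$. For $\lambda\le\lambda_0$, apply the construction above with $b=0$ and with $\eps/2$ in place of $\eps$. It produces hard instances $G$ of maximum degree $O_\eps(1/\lambda)$ with
\begin{equation}\label{eq:theta-hardcore}
\theta(G)\le\frac{1+3\eps/4}{\lambda}.
\end{equation}
This proves part 1 for $\lambda\le\lambda_0$. If $\lambda>\lambda_0$ and $\theta$ is large, then $\lambda>\lambda_c(\lfloor\theta\rfloor)$. In that case Lemma~\ref{lem:slysun} applies, since $\theta(G)$ is at most the maximum degree.

For part 2, let $\theta=2\sqrt{\Delta-1}$. Asymptotic notation now refers to $\Delta\to\infty$, uniformly in $\lambda$. The graph $G$ has maximum degree $O_\eps(\sqrt\Delta)$, and $\theta(G)\le\theta-2$ by \eqref{eq:theta-hardcore}. We extend it to a $\Delta$-regular graph $G'$ in three steps.
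\begin{enumerate}
\item Give each $u\in V(G)$ exactly $\Delta-\deg(u)$ new neighbors, called \emph{ports}. Arrange them in two cliques whose sizes differ by at most one.
\item Give each port $\lceil\Delta^{3/4}\rceil$ or $\lceil\Delta^{3/4}\rceil+1$ new leaves, called \emph{guards}. Choose the number so that the degree of the port is odd.
\item Since $\Delta$ is odd, every port and guard now lacks an even number of edges. Supply them by attaching \emph{fillers}. A filler is a new copy of $K_{\Delta+1}$ with one edge removed. The two ends of that edge, its \emph{terminals}, are joined to the port or guard.
\end{enumerate}

\noindent\emph{The minimum eigenvalue.}
We bound $x^\intercal A_{G'}x$ from below by a sum of terms $-\omega x_v^2$, and say that such a term charges $\omega$ to $v$.

The edges of $G$ charge $\theta-2$ to each vertex of $G$. Each clique formed by a vertex $u$ and one group of its ports charges $1$ to its members. Each filler charges $2$ to its members.

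Every other edge joins a port or guard $p$ to a guard or terminal $v$ attached to it. For such an edge we use
\[
2x_px_v\ge-\frac2\theta x_p^2-\frac\theta2x_v^2 .
\]
A vertex plays the role of $p$ at most $\Delta-1$ times, for a total charge of at most $\theta/2$. It plays the role of $v$ at most once.

So the total charge is at most $\theta$ for an original vertex, $1+\theta/2$ for a port, $\theta$ for a guard, and $2+\theta/2$ for a filler vertex. Hence $\theta(G')\le\theta$.

\medskip\noindent\emph{The partition function.}
We sum out the new vertices, starting with the fillers. Up to a constant factor in $Z$, each filler multiplies the activity of the vertex it is attached to by
\[
\frac{1+(\Delta-1)\lambda}{1+(\Delta+1)\lambda+\lambda^2}\in\Big[1-\frac3\Delta,\,1\Big].
\]
So each guard has effective activity at least $\lambda e^{-2}$. Each port then has effective activity at most
\[
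(1+\lambda e^{-2})^{-\Delta^{3/4}}=e^{-\Omega(\Delta^{1/4})}.
\]
Summing out a clique of ports divides the activity of $u$ by one plus the total effective activity of the clique.

Therefore $Z(G')=C\,\widetilde Z$, where $C$ is computable in polynomial time and $\widetilde Z$ is the hardcore partition function of $G$ with activities $\lambda_u\in[(1-o(1))\lambda,\lambda]$. Since $0\le\partial\log Z/\partial\lambda_u\le1$, the bound \eqref{eq:size} gives
\[
|\log\widetilde Z-\log Z(G)|\le o(1)\,\lambda\,|V(G)|\le\gamma MN .
\]
An FPRAS for $Z(G')$ thus estimates $\log Z(G)$ within $2\gamma MN$. As in the proof of Theorem~\ref{thm:transition}, this implies $\mathsf{NP}=\mathsf{RP}$.
\end{proof}

\end{document}
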